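\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\loc}{{\rm loc}}

\begin{document}

\title{Maximizers for Sogge's spectral cluster inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best high frequency constant in Sogge's $L^2\to L^p$ inequality for $2<p<2(n+1)/(n-1)$, on closed manifolds of any dimension $n\ge2$ and for spectral windows of any width. Maximizing sequences consist of two beams of equal modulus that run along one geodesic in opposite directions. For shrinking windows on a generic surface we obtain the constant in closed form.
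\end{abstract}

\maketitle

\section{Main result}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n=d+1\ge2$ and let $P=\sqrt{-\Delta_g}$. The counterpart on $M$ of the Stein--Tomas theorem is Sogge's inequality \cite{So1},
\begin{equation}\label{sogge}
\|\1_{[\la,\la+1]}(P)\|_{L^2\to L^p}\le C\la^{\sigma},\qquad \sigma=\frac d2\Big(\frac12-\frac1p\Big),
\end{equation}
which holds for $\la\ge1$ and $2\le p\le q:=2+4/d$. The exponent $\sigma$ cannot be lowered on any manifold.

We fix $2<p<q$ and ask for the best constant. For windows of width $\delta\ge0$ it is
$$
\cR_\delta:=\lim_{\epsilon\downarrow\delta}\ \limsup_{\la\to\infty}\ \la^{-p\sigma}\,\|\1_{[\la,\la+\epsilon]}(P)\|_{L^2\to L^p}^p\,.
$$
By monotonicity, the outer limit can be omitted for all but countably many $\delta$. The number $\cR_0$ corresponds to shrinking windows and bounds the growth of eigenfunctions.

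The question of extremal functions goes back to Stanton and Weinstein \cite{SW}, who showed that on the two-sphere highest weight harmonics are local maximizers for $p=4$. On general manifolds, research has concentrated on orders of magnitude. Sogge and Zelditch \cite{SZ} asked which geometric features govern the range $p\le q$. Bourgain \cite{Bo}, Sogge \cite{So3} and Blair and Sogge \cite{BS} related large $L^p$ norms to mass in tubes of radius $\la^{-1/2}$ around geodesics; see \cite{GWX,Bl} for recent developments. Sharp rates for logarithmic windows are known under assumptions on curvature or conjugate points \cite{HS,Zh}. These results do not give the value of $\cR_\delta$.

Our formula involves a Schr\"odinger operator attached to each unit speed geodesic $\gamma$. Let $N\gamma$ be the normal bundle. Its base is $\R$ if $\gamma$ is not closed, and $\R/T_0\mathbb Z$ if $\gamma$ has least period $T_0$. A parallel orthonormal frame $E_1,\dots,E_d$ provides coordinates $(t,y)\in\R\times\R^d$, in which Jacobi fields satisfy $J''+R(t)J=0$. Put
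$$
L=i\partial_t+\tfrac12\Delta_y-\tfrac12\langle R(t)y,y\rangle .
$$
If $\cU(t)$ is the unitary propagator of $Lw=0$, then $L=\cU\,(i\partial_t)\,\cU^{-1}$. This defines a self-adjoint operator $L_\gamma$ in $L^2(N\gamma)$. We set
$$
\cS_\delta(\gamma):=\sup_{I}\|\1_I(L_\gamma)\|^p_{L^2(N\gamma)\to L^p(N\gamma)},\qquad
c_p:=\frac{2^{p/2}}{\sqrt\pi}\,\frac{\Gamma(\frac{p+1}2)}{\Gamma(\frac{p+2}2)}\,,
$$
where $I$ runs through the closed intervals of length $\delta$.

We call $g$ \emph{clean} if, for every closed geodesic and each of its periods, the nearby fixed points of the Poincar\'e map form a submanifold whose tangent space is the fixed space of the linearization. Round spheres and flat tori are clean. So are \emph{bumpy} metrics, for which all closed geodesics and their iterates are nondegenerate. These include the negatively curved metrics and form a residual set \cite{An}.

\begin{theorem}\label{main}
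Let $2<p<q$ and $\delta\ge0$. If $\delta>0$, assume that $g$ is clean. Then
$$
\cR_\delta=c_p\,\sup_\gamma\cS_\delta(\gamma)\,.
$$
If this number is positive, it is attained by some geodesic $\gamma$, some interval $I$ and some function on $N\gamma$.
\end{theorem}

Cleanness serves only to simplify the right side. Theorem \ref{general} below gives $\cR_\delta$ for every metric and every $\delta$, in terms of a slightly larger class of model operators.

Next we describe the functions that realize $\cR_\delta$. A \emph{cluster sequence} is a normalized sequence $(u_j)\subset L^2(M)$ such that $u_j$ has $P$-spectrum in $[\la_j-\epsilon_j,\la_j+\epsilon_j]$, where $\la_j\to\infty$ and $\epsilon_j\to\delta/2$. It is \emph{maximizing} if $\la_j^{-p\sigma}\int|u_j|^p\to\cR_\delta$. For geodesics $\gamma_j$ with parallel frames $E_{j,i}$ we write
$$
F_j(t,y)=\exp_{\gamma_j(t)}\Big(\la_j^{-1/2}\sum_i y_iE_{j,i}(t)\Big),\qquad \cT_j(R)=F_j([-R,R]\times B_R)\,.
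$$

\begin{theorem}\label{structure}
Let $g$ be arbitrary, let $\cR_\delta>0$ and let $(u_j)$ be maximizing. Along a subsequence there are geodesics $\gamma_j$ and functions $w^\pm$ with $|w^+|=|w^-|$ such that
$$
\la_j^{-d/4}u_j\circ F_j-e^{i\la_jt}w^+-e^{-i\la_jt}\,\overline{w^-}\to0\quad\text{in }L^2_\loc(\R\times\R^d)
$$
and $\lim_{R\to\infty}\liminf_{j\to\infty}\int_{\cT_j(R)}|u_j|^2=1$.
\end{theorem}

On generic surfaces the remaining variational problem can be solved when $\delta=0$. Along an elliptic closed geodesic of least period $T$, let $Z$ be a complex Jacobi field which is an eigenvector of the linearized Poincar\'e map, normalized by $\operatorname{Im}(\overline ZZ')=1$.

\begin{proposition}\label{surf}
Let $n=2$, let $g$ be bumpy and let $2<p<6$. Then
$$
\cR_0=c_p\,\sqrt{2/p}\ \pi^{(2-p)/4}\ \max_\gamma\ T^{-p/2}\int_0^T|Z(t)|^{1-p/2}\,dt\,.
$$
The maximum is over the elliptic closed geodesics, and is zero if there are none.
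\end{proposition}

The idea behind these results is that of Frank, Lieb and Sabin \cite{FLS}. They showed that a concentrating sequence for the Stein--Tomas inequality does best by placing equal profiles at two antipodal frequencies, and that the gain over a single profile is the factor $c_q$. This mechanism had been found for even exponents by Christ and Shao \cite{CS}. In \cite{FLS} it yields a threshold that has to be exceeded in order to obtain compactness. In our problem concentration always takes place, so the threshold is the sharp constant itself. The two antipodal frequencies become the two orientations of a geodesic.

There is also a second non-local effect, which is absent in Euclidean space. A geodesic can return to within $O(\la^{-1/2})$ of itself, and the profiles then have to match after the return. This imposes a boundary condition on $L$, in general twisted by a Galilean transformation. As in \cite{FLS}, we conclude by the method of the missing mass, which originates in \cite{Li,BN}. We use it in the iterated form familiar from profile decompositions \cite{Ge}. Our trial functions are variants of the classical Gaussian beams \cite{Ra}.

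We do not treat the critical exponent $p=q$. For individual eigenfunctions our results give an upper bound, which we do not claim to be attained on every manifold.

Section \ref{sec:mmm} reduces both theorems to four propositions. Section \ref{sec:geo} contains the geometric preliminaries, Sections \ref{sec:conv}--\ref{sec:twist} prove the four propositions, and Section \ref{sec:surf} deals with surfaces.

\section{Scheme of the proof. The missing mass}\label{sec:mmm}

We pass to subsequences freely and often write $\la$ for $\la_j$. From now on $M$ carries the measure $\mu_j=\la_j^{d/2}\,\mathrm{vol}$, the norms $\|\cdot\|_s$ on $M$ refer to $\mu_j$, and cluster sequences are normalized by $\|u_j\|_2=1$. This absorbs all powers of $\la$. Thus $\cR_\delta$ is the largest possible limit of $\|u_j\|_p^p$, and \eqref{sogge} for the exponent $q$ gives
\begin{equation}\label{lq}
\limsup_j\|u_j\|_q\le C\,.
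\end{equation}
In particular, sets with $\mu_j$-measure tending to zero contribute neither to $\|u_j\|_2$ nor to $\|u_j\|_p$.

An \emph{axis} is a sequence of geodesics $\gamma_j$ which, together with their frames, converge to a geodesic $\gamma$. For unit tangent vectors, $v_j\approx v_j'$ means that their distance is $O(\la_j^{-1/2})$. The \emph{return time} $T$ of an axis is the least positive number such that, along some subsequence,
\begin{equation}\label{return}
\dot\gamma_j(T_j)\approx\dot\gamma_j(0)\quad\text{for some } T_j\to T\,.
\end{equation}
We pass to such a subsequence. Any such $T$ is a period of $\gamma$, so a least one exists if there is any. Otherwise we put $T=\infty$.

Suppose that $T<\infty$. Let $O$ be the holonomy, so that $(t+T,O^{-1}y)$ and $(t,y)$ represent the same normal vector. For a Jacobi field $J$ along $\gamma$ define
$$
(\tau w)(t,y)=w(t+T,O^{-1}y),\qquad (G_Jw)(t,y)=e^{-i\langle J',y\rangle-\frac i2\langle J,J'\rangle}\,w(t,y+J(t))\,.
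$$
Both operators commute with $L$. In Lemma \ref{deck} we associate to the axis a Jacobi field $J$ and a phase $\alpha$, and we put $\cD=e^{-i\alpha}G_J^{-1}\tau$.

The \emph{model} of the axis is the space of functions with $\cD w=w$, with norms taken over $X=[0,T)\times\R^d$. If $T=\infty$, we take $X=\R\times\R^d$ and impose no condition. After conjugation with $\cU$, the condition $\cD w=w$ becomes a unitary boundary condition for $i\partial_t$. Hence $L$ is self-adjoint in $L^2(X)$. We call $w$ \emph{band-limited} if its $L$-spectrum lies in $[-\delta/2,\delta/2]$, and we define
$$
\tilde\cS_\delta:=\sup\ \|w\|_p^p\,/\,\|w\|_2^p\,.
$$
The supremum is over all sequences $(\la_j)$, all axes and all band-limited $w\ne0$ in their models. It is zero if there is no such $w$.

For functions $a,b$ on $X$ let
$$
\Phi_s(a,b)=\int_X\frac1{2\pi}\int_0^{2\pi}|a+e^{i\theta}b|^s\,d\theta\,dt\,dy\,.
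$$
This depends only on $|a|$ and $|b|$, and $\Phi_2(a,b)=\|a\|_2^2+\|b\|_2^2$. By the lemma on equal profiles \cite[Lem.~6.1]{FLS},
\begin{equation}\label{equal}
\Phi_p(a,b)\le c_p\big(\|a\|_p^2+\|b\|_p^2\big)^{p/2},\quad\text{with equality if and only if }|a|=|b|\,.
\end{equation}

Here are the ingredients of the proof. The notation $\lim_R\lim_j$ means that the upper and the lower limit in $j$ tend to the same value as $R\to\infty$.

\begin{proposition}\label{profiles}
Given a cluster sequence and an axis, there are, along a subsequence, band-limited functions $w^\pm$ in the model such that
$$
u_j\circ F_j-e^{i\la t}w^+-e^{-i\la t}\,\overline{w^-}\to0\quad\text{in }L^p_\loc\,,
$$
and $\lim_R\lim_j\int_{\cT_j(R)}|u_j|^s\,d\mu_j=\Phi_s(w^+,w^-)$ for $s=2$ and $s=p$.
\end{proposition}

\begin{proposition}\label{conc}
For every $r>0$ there is a $c(r)>0$ with the following property. If $(u_j)$ is a cluster sequence and $\Omega_j\subset M$ satisfy $\liminf\int_{\Omega_j}|u_j|^pd\mu_j\ge r$, then along a subsequence there is an axis with $\int_{\Omega_j\cap\cT_j(2)}|u_j|^2d\mu_j\ge c(r)$.
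\end{proposition}

\begin{proposition}\label{trial}
$\cR_\delta\ge c_p\,\tilde\cS_\delta$. In particular, $\tilde\cS_\delta<\infty$.
\end{proposition}

We also need one geometric fact. Two axes are \emph{linked} if $\dot{\tilde\gamma}_j(0)\approx\pm\dot\gamma_j(s_j)$ for a bounded sequence $(s_j)$. In that case, for each $R$ there is an $R'$ with $\tilde\cT_j(R)\subset\cT_j(R')$. If, on the other hand, no subsequence is linked, then Lemma \ref{overlap} shows that
\begin{equation}\label{disjoint}
\mu_j\big(\cT_j(R)\cap\tilde\cT_j(R)\big)\to0\quad\text{for every }R\,.
\end{equation}

\begin{theorem}\label{general}
For every metric and every $\delta\ge0$ one has $\cR_\delta=c_p\,\tilde\cS_\delta$. If this number is positive, the supremum defining $\tilde\cS_\delta$ is attained.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{general} and \ref{structure}]
By Proposition \ref{trial} we may assume $\cR_\delta>0$. Let $(u_j)$ be maximizing. Suppose that we have found $K\ge0$ axes which pairwise satisfy \eqref{disjoint}. Denote their tubes by $\cT^k_j(R)$ and their profiles by $w_k^\pm$, and put
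$$
m_k=\Phi_2(w_k^+,w_k^-),\qquad e_k=\Phi_p(w_k^+,w_k^-),\qquad r_K=\cR_\delta-\sum_{k\le K}e_k\,.
$$
By Proposition \ref{profiles}, \eqref{disjoint} and \eqref{lq},
$$
\sum_{k\le K}m_k\le1\qquad\text{and}\qquad r_K=\lim_R\lim_j\int_{M\setminus\bigcup_k\cT_j^k(R)}|u_j|^p\,d\mu_j\,.
$$
If $r_K=0$, we stop. Otherwise choose $R_j\to\infty$ so slowly that the sets $\Omega_j=M\setminus\bigcup_k\cT_j^k(R_j)$ satisfy $\liminf\int_{\Omega_j}|u_j|^pd\mu_j\ge r_K$. Proposition \ref{conc} produces a new axis. Its tube $\cT_j(2)$ meets $\Omega_j$, so no subsequence is linked with an earlier axis, and \eqref{disjoint} persists. Moreover, $m_{K+1}\ge c(r)$ whenever $r_K\ge r$.

Since the total mass is at most one, either the process stops or $r_K\to0$. In the second case we take a diagonal subsequence. In both cases \eqref{equal} and the definition of $\tilde\cS_\delta$ give
$$
\cR_\delta=\sum_ke_k\le c_p\sum_k\big(\|w_k^+\|_p^2+\|w_k^-\|_p^2\big)^{p/2}\le c_p\,\tilde\cS_\delta\sum_km_k^{p/2}\le c_p\,\tilde\cS_\delta\,.
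$$
By Proposition \ref{trial}, all these inequalities are equalities. As $p>2$, the last one forces a single axis, with $m_1=1$, so that no mass is missing. The first one gives $|w_1^+|=|w_1^-|$. The second one says that $w_1^\pm$ are maximizers for $\tilde\cS_\delta$.
\end{proof}

Theorem \ref{main} follows from Theorem \ref{general} and the next statement.

\begin{proposition}\label{twist}
If $\delta=0$ or if $g$ is clean, then $\tilde\cS_\delta=\sup_\gamma\cS_\delta(\gamma)$. If the left side is attained, then so is the right side.
\end{proposition}

\section{Geodesics that almost close}\label{sec:geo}

We use Fermi coordinates $(t,\xi)$ along $\gamma_j$, so that $\xi=\la^{-1/2}y$. In these coordinates, uniformly in $j$,
\begin{equation}\label{fermi}
g_{tt}=1-\langle R_j(t)\xi,\xi\rangle+O(|\xi|^3),\quad g_{t\xi}=O(|\xi|^2),\quad g_{\xi\xi}=\mathrm{Id}+O(|\xi|^2)\,.
\end{equation}
If $I$ is a short interval, $F_j$ is injective on $I\times B_R$ for large $j$. Its Jacobian with respect to $\mu_j$ tends to one.

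\begin{lemma}\label{overlap}
Consider two axes, possibly equal, and compact intervals $I,\tilde I$. If $\mu_j(F_j(I\times B_R)\cap\tilde F_j(\tilde I\times B_R))$ does not tend to zero, then along a subsequence $\dot{\tilde\gamma}_j(\tilde s_j)\approx\pm\dot\gamma_j(s_j)$ with $s_j\in I$ and $\tilde s_j\in\tilde I$.
\end{lemma}

\begin{proof}
We may assume that both intervals are short. If the intersection has measure at least $c>0$, it contains two points whose $t$-coordinates differ by at least $c'>0$. Hence two points of $\gamma_j(I)$ at distance at least $c'$ lie within $O(\la^{-1/2})$ of $\tilde\gamma_j(\tilde I)$. The claim follows because a short geodesic depends smoothly on its two distinct endpoints.
\end{proof}

For a bounded, compactly supported function $\varphi$ on $\R\times\R^d$ we define a function on $M$ by
$$
(B_j\varphi)(x)=\sum_{F_j(t,y)=x}e^{i\la t}\varphi(t,y)\,,
$$
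where the sum is over preimages in the support of $\varphi$.

\begin{lemma}\label{deck}
Let $T<\infty$. Along a subsequence there are a Jacobi field $J$ and $\alpha\in\R$ such that $\cD=e^{-i\alpha}G_J^{-1}\tau$ satisfies
$$
\|B_j\varphi-B_j\cD\varphi\|_s\to0\qquad\text{for all }\varphi\in C_c(\R\times\R^d),\ 1\le s<\infty\,.
$$
\end{lemma}

\begin{proof}
Changing $T_j$ by $O(\la^{-1/2})$, we may assume that $\gamma_j(T_j)$ has Fermi coordinate $t=0$. On compact time intervals we write the returning strand in Fermi coordinates as
$$
\gamma_j(t+T_j)=\big(t+\la^{-1}c_j(t),\ \la^{-1/2}J_j(t)\big)\,.
$$
By \eqref{return} and the smoothness of the geodesic flow, a subsequence of $J_j$ converges with its derivatives to a Jacobi field $J$. The strand has unit speed, so \eqref{fermi} gives
$$
2c_j'\to\langle RJ,J\rangle-|J'|^2=-\langle J,J'\rangle'.
$$
After a further change of $T_j$ by $O(\la^{-1})$, we have $c_j\to-\frac12\langle J,J'\rangle$.

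Consider the normal vector to the strand with components $O^{-1}y$ in the frame $E_{j,i}(t+T_j)$. Its $\xi$-component tends to $y$. Orthogonality to the tangent then shows that its $t$-component is $-\la^{-1/2}(\langle J',y\rangle+o(1))$. The Christoffel symbols are $O(\la^{-1/2})$ in the tube, so over distances $O(\la^{-1/2})$ the exponential map is affine up to $O(\la^{-3/2})$. Therefore
\begin{equation}\label{change}
F_j(t+T_j,O^{-1}y)=F_j\big(t+\la^{-1}\Theta_j,\ Y_j\big),
\end{equation}
where, locally uniformly,
$$
\Theta_j\to-\langle J',y\rangle-\tfrac12\langle J,J'\rangle,\qquad Y_j\to y+J(t)\,.
$$
Let $e^{i\alpha}$ be a limit point of $e^{-i\la T_j}$. By linearity we may assume that $\varphi$ has short support in $t$. At the point \eqref{change} we then have
$$
B_j\varphi=e^{i\la t-i\alpha}\,\tau\varphi(t,y)+o(1),\qquad B_j\cD\varphi=e^{i\la t}\,G_J\cD\varphi(t,y)+o(1)\,,
$$
and the main terms agree. The errors are uniform and the supports have bounded $\mu_j$-measure.
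\end{proof}

\begin{lemma}\label{integrate}
\emph{(i)} If $K\subset\overline X$ is compact, the set of points with more than one preimage under $F_j|_K$ has $\mu_j$-measure tending to zero.

\emph{(ii)} Let $s\in\{2,p\}$ and $\sup\|f_j\|_q<\infty$. If $f_j\circ F_j-e^{i\la t}a-e^{-i\la t}b\to0$ in $L^s_\loc(\overline X)$, then $\lim_R\lim_j\int_{\cT_j(R)}|f_j|^sd\mu_j=\Phi_s(a,b)$.
\end{lemma}

\begin{proof}
(i) If $T<\infty$, we discard the part $t>T-\eta$, which has measure $O(\eta)$. Divide the remaining times into short intervals. On the union of two adjacent ones $F_j$ is injective. If two non-adjacent ones had an overlap that is not negligible, Lemma \ref{overlap} would give $\dot\gamma_j(\tilde s_j)\approx\pm\dot\gamma_j(s_j)$ with $\tilde s_j-s_j\to T'\in(0,T)$. The minus sign is impossible, since $\dot\gamma$ would then vanish halfway between the two limiting times. The plus sign contradicts the minimality of $T$.

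(ii) For compact $K\subset\overline X$, part (i) and the $L^q$ bound give
$$
\int_{F_j(K)}|f_j|^sd\mu_j=\int_K|a+e^{-2i\la t}b|^s\,dt\,dy+o(1)\,.
$$
The fast phase averages out in the limit, as in \cite[Sec.~6]{FLS}. If $T=\infty$, this is the claim. If $T<\infty$, we use \eqref{change} repeatedly to see that $\cT_j(R)$ is contained in $F_j([0,T]\times B_{R'})$ for some $R'$, up to a set of vanishing measure. Also $F_j([0,T]\times B_R)\subset\cT_j(R)$ for $R\ge T$.
\end{proof}

\section{Convergence to a pair of profiles}\label{sec:conv}

In this section we prove Proposition \ref{profiles}. Fix $\chi\in\mathcal S(\R)$ with $\chi(0)=1$ and $\hat\chi\ge0$ supported in $(\rho_0,2\rho_0)$. We take $\rho_0$ small compared with the injectivity radius, and so small that $|\chi|\ge1/2$ on $[-\delta-1,\delta+1]$. Let $\rho$ denote the Riemannian distance. By \cite[Lem.~5.1.3]{So2}, $\chi(\la-P)$ coincides, up to a kernel that is $O(\la^{-\infty})$, with
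$$
Sf(z)=\int_Me^{i\la\rho(z,x)}a_\la(z,x)f(x)\,d\mu_j(x)\,.
$$
The amplitudes $a_\la$ are bounded in $C^\infty$ and supported where $\rho_0/2\le\rho\le4\rho_0$. By \eqref{sogge}, $S$ is uniformly bounded from $L^2(\mu_j)$ to $L^q(\mu_j)$. If $\|u_j\|_2\le1$ and $u_j$ has spectrum in $[\la-\delta-1,\la+\delta+1]$, then
\begin{equation}\label{repro}
u_j=Sf_j+o_{L^2}(1)\qquad\text{with}\quad\|f_j\|_2\le2\,.
\end{equation}

\begin{lemma}\label{strong}
Let $u_j$ be as in \eqref{repro}. Let $a^\pm$ be the weak limits in $L^2_\loc$ of $e^{\mp i\la t}u_j\circ F_j$. Then $u_j\circ F_j-e^{i\la t}a^+-e^{-i\la t}a^-\to0$ in $L^p_\loc$.
\end{lemma}

\begin{proof}
By \eqref{lq} it suffices to prove convergence in $L^2(I\times B_R)$, where $|I|\le\rho_0/10$. Put $\Omega=F_j(I\times B_R)$. All points $x$ within $4\rho_0$ of $\Omega$ lie in one Fermi chart, and we write $x=F_j(s,y')$. Let $\beta_K(x)=\beta(y'/K)$, where $\beta\in C_c^\infty$, $0\le\beta\le1$ and $\beta=1$ on the unit ball.

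\emph{The part near the axis.} By the first variation formula, $\rho-|t-s|$ vanishes to second order when both points are on $\gamma_j$. Hence $\la\rho(F_j(t,y),F_j(s,y'))-\la|t-s|$ is bounded in $C^1$ for bounded $y,y'$ and $|t-s|\ge\rho_0/4$. Splitting the integral according to the sign of $t-s$, we obtain
$$
S(\beta_Kf_j)\circ F_j=e^{i\la t}a^+_{j,K}+e^{-i\la t}a^-_{j,K}\,.
$$
For fixed $K$, the functions $a^\pm_{j,K}$ are bounded in $C^1(I\times B_R)$, and hence precompact.

\emph{The part far from the axis.} We claim that
\begin{equation}\label{far}
\lim_{K\to\infty}\limsup_j\|\1_\Omega S(1-\beta_K)\|_{L^2\to L^2}=0\,.
\end{equation}
Let $V=\1_\Omega S(1-\beta_K)$, and cut $\Omega$ into pieces of length $\kappa$ in $t$. Each piece has measure at most $C_R\kappa$. By H\"older's inequality and the $L^q$ bound for $S$, the blocks of $VV^*$ belonging to equal or adjacent pieces have total norm at most $C_R\kappa^{1-2/q}$.

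The remaining blocks have the kernel
$$
k(z,z')=\int e^{i\la(\rho(z,x)-\rho(z',x))}a_\la(z,x)\overline{a_\la(z',x)}\,(1-\beta_K(x))^2\,d\mu_j(x)\,,
$$
where the $t$-coordinates of $z$ and $z'$ differ by at least $\kappa$. Decompose smoothly into dyadic shells on which the distance from $x$ to the axis is comparable to $\vartheta\gtrsim K\la^{-1/2}$.

Suppose first that $z,z'$ lie on the axis, and let $\omega=|\nabla_x\rho(z,x)-\nabla_x\rho(z',x)|$. The geodesic from $x$ through $z$ passes within $C\omega$ of $z'$. It therefore makes an angle at most $C\omega/\kappa$ with the axis, and so $\vartheta\le C\omega/\kappa$. Moving $z$ and $z'$ within $\Omega$ changes $\omega$ by $O(R\la^{-1/2})$. Thus $\omega\ge c\kappa\vartheta$ in general, provided $K\gg R/\kappa$.

All derivatives of $\rho$ are bounded, and each derivative of the amplitude costs $\vartheta^{-1}$. So every integration by parts gains a factor $C_\kappa(\la\vartheta^2)^{-1}$. After $d$ integrations,
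$$
|k(z,z')|\le C_\kappa\sum_\vartheta\la^{d/2}\vartheta^d(\la\vartheta^2)^{-d}\le C_\kappa K^{-d}\,.
$$
Since $\mu_j(\Omega)\le C_R$, we get \eqref{far} by letting first $K\to\infty$ and then $\kappa\to0$.

\emph{Conclusion.} Let $a_K^\pm$ be limits of $a^\pm_{j,K}$. Since $e^{\pm2i\la t}\rightharpoonup0$, \eqref{repro} and \eqref{far} imply that $a_K^\pm\to a^\pm$ in $L^2(I\times B_R)$ as $K\to\infty$. Another application of \eqref{far} proves the lemma.
\end{proof}

We introduce
$$
A_j=\frac{\Delta_g+\la^2}{2\la}\,,\qquad\text{and define $L_j$ by}\quad e^{-i\la t}(A_ju)\circ F_j=L_j\big(e^{-i\la t}u\circ F_j\big)\,.
$$
By \eqref{fermi}, the coefficients of the differential operator $L_j$ converge in $C^\infty_\loc$ to those of $L$. The potential arises from $-\frac\la2(g^{tt}-1)$. Note also that $A_jB_j\varphi=B_jL_j\varphi$ for $\varphi\in C_c^\infty$.

\begin{proof}[Proof of Proposition \ref{profiles}]
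Put $w^+=a^+$ and $w^-=\overline{a^-}$. The statements about limits follow from Lemmas \ref{strong} and \ref{integrate}. In particular, $\|w^+\|_{L^2(X)}\le1$. For $\varphi\in C_c$ we have
$$
\int u_j\,\overline{B_j\varphi}\,d\mu_j\to\int_{\R\times\R^d}w^+\,\overline\varphi\,dt\,dy\,,
$$
so Lemma \ref{deck} gives $\cD w^+=w^+$ when $T<\infty$.

Now apply the same argument to $A_j^ku_j$. This function has the same spectral localization as $u_j$, and its norm is at most $(\delta/2+o(1))^k$. Since $L_j\to L$, its first profile is $L^kw^+$ in the sense of distributions. Hence
$$
\|L^kw^+\|_{L^2(X)}\le(\delta/2)^k\qquad\text{for all }k\ge1\,.
$$
The propagator $\cU(t)$ preserves the Schwartz space, so we may test with $\eta(t)\,\cU(t)\phi$, where $\eta\in C_c^\infty(\R)$ and $\phi$ is a Schwartz function. This shows that $w^+$ lies in the domain of every power of the self-adjoint operator $L$. By the spectral theorem it is band-limited. Replacing $u_j$ by $\overline{u_j}$ gives the same conclusions for $w^-$.
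\end{proof}

\section{Finding a beam}\label{sec:comp}

We use the following refinement of Sogge's inequality. There is an exponent $s\in(2,q)$ such that, for every $\eta>0$, all $f$ and all $W\ge0$,
\begin{equation}\label{kn}
\int|Sf|^2\,W\,d\mu_j\le\|f\|_2^2\Big(\eta\,\|W\|_{s/(s-2)}+C_\eta\sup_{\cT}\int_\cT W\,d\mu_j\Big).
\end{equation}
Here $\cT$ runs through the $\la^{-1/2}$-neighborhoods of unit geodesic segments. This is the main estimate of \cite[Sec.~2]{So3} for $n=2$, with $s=4$, and of \cite[Sec.~2]{BS} for $n\ge3$, with any $2(n+2)/n<s<q$. In those papers the weight is written as the $(s-2)$-th power of the modulus of an arbitrary function, and the input is restricted to a hypersurface. One obtains \eqref{kn} by a partition of unity, integration over the hypersurfaces and the Cauchy--Schwarz inequality.

\begin{proof}[Proof of Proposition \ref{conc}]
By \eqref{lq}, the set where $|u_j|<a$ contributes at most $a^{p-2}$ to $\|u_j\|_p^p$, and the set where $|u_j|>1/a$ at most $Ca^{q-p}$. So there is an $a=a(r)>0$ such that
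$$
E_j=\{x\in\Omega_j:\ a\le|u_j(x)|\le1/a\}
$$
satisfies $\int_{E_j}|u_j|^pd\mu_j\ge r/2$ for large $j$. Consequently $a^pr/2\le\mu_j(E_j)\le a^{-2}$. Inequality \eqref{kn} with $W=\1_{E_j}$ and \eqref{repro} give
$$
a^2\mu_j(E_j)\le4\eta\,\mu_j(E_j)^{1-2/s}+4C_\eta\sup_\cT\mu_j(E_j\cap\cT)+o(1)\,.
$$
Choosing $\eta$ small in terms of $r$, we find tubes with $\mu_j(E_j\cap\cT)\ge c'(r)$. Their central geodesics form an axis along a subsequence, and $\cT\subset\cT_j(2)$. Since $|u_j|\ge a$ on $E_j$, we can take $c(r)=a^2c'(r)$.
\end{proof}

\section{Trial functions}\label{sec:trial}

\begin{proof}[Proof of Proposition \ref{trial}]
Fix an axis and a band-limited $w$ in its model, with $\|w\|_2=1$. For $\varphi\in C_c^\infty(\R\times\R^d)$ let $\Sigma\varphi=\sum_{l\in\mathbb Z}\cD^l\varphi$ if $T<\infty$, and $\Sigma\varphi=\varphi$ if $T=\infty$. Put
$$
W=\Sigma\varphi,\qquad v_j=B_j\varphi+\overline{B_j\varphi}\,.
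$$
By Lemma \ref{deck} and a partition of unity in $t$, we may replace $\varphi$ by $\1_XW$ when computing limits of norms. Lemma \ref{integrate} and the case of equality in \eqref{equal} then give
\begin{equation}\label{limits}
\|v_j\|_2^2\to2\|W\|_2^2,\qquad\|v_j\|_p^p\to c_p\big(2\|W\|_p^2\big)^{p/2}.
\end{equation}
Since $A_j^kB_j\varphi=B_jL_j^k\varphi$ and $L$ commutes with $\Sigma$, we also have
\begin{equation}\label{moments}
\|A_j^kv_j\|_2\to\sqrt2\,\|L^kW\|_2\,.
\end{equation}

The function $w$ can be approximated by functions $\Sigma\varphi$ in the graph norm of $L^k$. To see this, multiply $w$ by a cutoff $\eta(t)$. For $T<\infty$ we take $\sum_l\eta(t+lT)=1$, so that $w=\Sigma(\eta w)$. For $T=\infty$ we take a wide cutoff. Then approximate $\cU^{-1}\eta w$ in $H^k(\R;L^2)$ by smooth, compactly supported, Schwartz-valued functions, apply $\cU$, and cut off in $y$.

Let $\delta/2<b<b'<\epsilon$. For each $k$ we can thus choose $W=W_k$ with
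$$
\|W_k-w\|_2\le1/k\qquad\text{and}\qquad\|L^kW_k\|_2\le b^k.
$$
Let $v_j^\perp$ be the part of $v_j$ with $P$-spectrum outside $[\la-\epsilon,\la+\epsilon]$. On this part of the spectrum $|A_j|\ge b'$ for large $j$. Hence \eqref{moments} yields
\begin{equation}\label{small}
\limsup_j\|A_jv_j^\perp\|_2\le\sqrt2\,b'\,(b/b')^k.
\end{equation}

Next we show that
\begin{equation}\label{tail}
\|v_j^\perp\|_2+\|v_j^\perp\|_p\le C_\epsilon\|A_jv_j^\perp\|_2\,.
\end{equation}
Only the $L^p$ norm needs an argument. Split the spectrum into intervals $[m,m+1)$. By \eqref{sogge}, the corresponding projection has norm at most $C((1+m)/\la)^\sigma$ from $L^2(\mu_j)$ to $L^p(\mu_j)$. On the part of this interval outside the window,
$$
|A_j|\ge c_\epsilon\,(1+|m-\la|)\,(\la+m)/\la\,.
$$
Since $\sigma<1$ and $\sum_m(1+|m-\la|)^{-2}\le C$, the Cauchy--Schwarz inequality gives \eqref{tail}.

We use $v_j-v_j^\perp$ as a trial function and let first $j\to\infty$ and then $k\to\infty$. By Fatou's lemma, $\liminf_k\|W_k\|_p\ge\|w\|_p$. So \eqref{limits}, \eqref{small} and \eqref{tail} imply
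$$
\limsup_{\la\to\infty}\la^{-p\sigma}\|\1_{[\la-\epsilon,\la+\epsilon]}(P)\|^p_{L^2\to L^p}\ge c_p\|w\|_p^p\,,
$$
where the operator norm refers to the Riemannian volume. It remains to let $\epsilon\downarrow\delta/2$.
\end{proof}

\section{Removing the twist}\label{sec:twist}

\begin{proof}[Proof of Proposition \ref{twist}]
We begin with the inequality $\ge$ and take the constant axis $\gamma_j=\gamma$. If $\gamma$ is not closed, the model is $L^2(N\gamma)$, and multiplication by $e^{iat}$ translates the spectrum of $L$. If $\gamma$ has least period $T_0$, then $T=T_0$ and $J=0$, and a suitable choice of $\la_j$ produces any phase $\alpha$. Multiplication by $e^{-i\alpha t/T_0}$ identifies the model with $L^2(N\gamma)$ and shifts the spectrum by $\alpha/T_0$. In both cases every interval of length $\delta$ occurs, so $\tilde\cS_\delta\ge\cS_\delta(\gamma)$.

For the converse, let $w\ne0$ be band-limited in the model of an axis with limit $\gamma$. We show that $\|w\|_p^p\le\cS_\delta(\gamma)\|w\|_2^p$. If $\gamma$ is not closed, this holds by definition. So let $\gamma$ have least period $T_0$, and write $T=NT_0$ with $N\in\mathbb N\cup\{\infty\}$.

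\emph{Step 1. If $T<\infty$, we may assume that $J=0$.} Let $\cP z=Oz(\cdot+T)$ be the linearized Poincar\'e map, acting on Jacobi fields $z$. We claim that the affine map $z\mapsto\cP z+J$ has a fixed point.

Suppose first that $\delta=0$, so that $Lw=0$. The Wigner function of $w(t)$ is transported by the Jacobi equation \cite[Ch.~4]{Fo}. It can therefore be regarded as a function $\mathbf W$ on the space of Jacobi fields that does not depend on $t$. It is continuous, not identically zero, and vanishes at infinity. The relation $\tau w=e^{i\alpha}G_Jw$ says that $\mathbf W(\cP z+J)=\mathbf W(z)$. Thus the affine map preserves the set $\{|\mathbf W|\ge\frac12\max|\mathbf W|\}$, which is compact with non-empty interior. It fixes the barycenter of this set.

Suppose now that $g$ is clean. Let $\Pi$ be the Poincar\'e map of $\gamma$ for the period $T$, and let $z_j$ be the point where $\gamma_j$ crosses the section. Then $\la^{1/2}(\Pi z_j-z_j)\to J$. Let $\bar z_j$ be a fixed point of $\Pi$ nearest to $z_j$. Cleanness gives $|z_j-\bar z_j|\le C|\Pi z_j-z_j|$, so along a subsequence $\la^{1/2}(z_j-\bar z_j)$ has a limit $\zeta$. By Taylor's formula $J=(\cP-1)\zeta$, and $-\zeta$ is the required fixed point.

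Let $J_0$ be a fixed point. We have $\tau G_{J_0}=G_{\cP J_0}\tau$, and $G_{z}G_{z'}$ equals $G_{z+z'}$ up to a constant phase. Hence $G_{J_0}w$ is an eigenfunction of $\tau$. It is band-limited and has the same norms as $w$, so we may replace $w$ by it.

\emph{Step 2. Reduction to the least period.} Let $\tau_0$ be the shift $\tau$ for the period $T_0$, and define
$$
w_\beta=\sum_le^{-il\beta}\,\tau_0^lw\,.
$$
If $N<\infty$ and $\tau w=e^{i\alpha}w$, the sum is over $0\le l<N$ and $e^{i\beta}$ runs through the $N$-th roots of $e^{i\alpha}$. If $N=\infty$, the sum is over $\mathbb Z$ and $e^{i\beta}$ runs through the unit circle. We write $\mathbb E$ for the average over $\beta$.

We have $\tau_0w_\beta=e^{i\beta}w_\beta$. The decomposition commutes with $L$, so almost every $w_\beta$ is band-limited. Moreover, $\mathbb E|w_\beta|^2=\sum_l|\tau_0^lw|^2$ pointwise. Let $X_0=[0,T_0)\times\R^d$. From $\ell^2\subset\ell^p$ and Minkowski's inequality we get
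\begin{align*}
\|w\|_{L^p(X)}^2&\le\Big\|\sum_l|\tau_0^lw|^2\Big\|_{L^{p/2}(X_0)}\le\mathbb E\|w_\beta\|^2_{L^p(X_0)}\\
&\le\cS_\delta(\gamma)^{2/p}\,\mathbb E\|w_\beta\|_{L^2(X_0)}^2=\cS_\delta(\gamma)^{2/p}\|w\|^2_{L^2(X)}\,.
\end{align*}
This is the claimed inequality. If $w$ attains $\tilde\cS_\delta$, equality holds throughout, and some $w_\beta\ne0$ attains $\cS_\delta(\gamma)=\tilde\cS_\delta$.
\end{proof}

The argument with the Wigner function also shows that $\cS_0(\gamma)>0$ forces the powers of $\cP$ to be bounded. Indeed, $\cP$ then preserves a compact set with non-empty interior. So only stable closed geodesics contribute to $\cR_0$, in line with the expectations expressed in \cite{SZ,So3}.

\section{Explicit constants on surfaces}\label{sec:surf}

Let $h_k$ be the normalized Hermite functions on $\R$, with $h_0(x)=\pi^{-1/4}e^{-x^2/2}$.

\begin{lemma}\label{hermite}
If $2<p<6$ and $k\ge1$, then $\|h_k\|_p^p<\|h_0\|_p^p=\sqrt{2/p}\,\pi^{(2-p)/4}$.
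\end{lemma}

\begin{proof}
We first treat $p=4$ by a rotation of two copies, in the spirit of \cite{HZ}. The function $h_k\otimes h_k$ is an eigenfunction of the planar harmonic oscillator, so
$$
h_k(x)h_k(x')=\sum_{m=0}^{2k}b_m\,h_{2k-m}\Big(\frac{x+x'}{\sqrt2}\Big)h_m\Big(\frac{x-x'}{\sqrt2}\Big),\qquad\sum_mb_m^2=1\,.
$$
Expanding in creation operators gives $b_0^2=4^{-k}\binom{2k}k\le\frac12$. Also $h_m(0)=0$ for odd $m$, and $h_{2l}(0)^2=\pi^{-1/2}4^{-l}\binom{2l}l$. Putting $x=x'$ and using orthogonality, we find
$$
\|h_k\|_4^4=\frac1{\sqrt2}\sum_mb_m^2\,h_m(0)^2\le\frac1{\sqrt{2\pi}}\Big(b_0^2+\frac{1-b_0^2}2\Big)\le\frac3{4\sqrt{2\pi}}\,.
$$
For $2<p\le4$, H\"older's inequality yields
$$
\|h_k\|_p^p\le\big(\|h_k\|_4^4\big)^{(p-2)/2}\le(9/32)^{(p-2)/4}\,\pi^{(2-p)/4}.
$$
This suffices, because $(32/9)^{(p-2)/2}>e^{(p-2)/2}>p/2$. For $4<p<6$ we use the bound $|h_k|\le\pi^{-1/4}$ of Indritz \cite{In}. It gives $\|h_k\|_p^p\le(9/32)^{1/2}\pi^{(2-p)/4}$, and $9/32<2/p$.
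\end{proof}

\begin{proof}[Proof of Proposition \ref{surf}]
On a bumpy surface, a closed geodesic is either hyperbolic or elliptic with a rotation angle that is an irrational multiple of $\pi$. Hyperbolic geodesics have $\cS_0(\gamma)=0$ by the remark at the end of Section \ref{sec:twist}. So do geodesics that are not closed, since $L_\gamma$ then has no eigenvalues.

Let $\gamma$ be elliptic with least period $T$. Put $r=|Z|$ and $\theta(t)=\int_0^tr^{-2}$. Then $r$ is $T$-periodic, $\theta'=(\arg Z)'$ and $r''+Rr=r^{-3}$. A direct computation shows that the functions
$$
w_k(t,y)=r^{-1/2}\,h_k(y/r)\,\exp\Big(\frac{ir'y^2}{2r}-i\big(k+\tfrac12\big)\theta(t)\Big),\qquad k\ge0,
$$
solve $Lw_k=0$. For each $t$ they form an orthonormal basis of $L^2(\R)$. They are eigenfunctions of $\tau$ with eigenvalues $\pm e^{-i(k+1/2)\theta(T)}$, and these are distinct because $\theta(T)/\pi$ is irrational. Hence every eigenfunction of $L_\gamma$ is a multiple of $e^{iat}w_k$ for some $a\in\R$ and some $k$, and every $k$ occurs. Since
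$$
\int_0^T\!\!\int_\R|w_k|^2\,dy\,dt=T,\qquad\int_0^T\!\!\int_\R|w_k|^p\,dy\,dt=\|h_k\|_p^p\int_0^Tr^{1-p/2}\,dt\,,
$$
Lemma \ref{hermite} gives
$$
\cS_0(\gamma)=\sqrt{2/p}\ \pi^{(2-p)/4}\,T^{-p/2}\int_0^T|Z|^{1-p/2}\,dt\,.
$$
The proposition, including the existence of a maximizing geodesic, now follows from Theorem \ref{main}.
\end{proof}

\end{document}
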